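\documentclass[11pt]{scrartcl}
\usepackage[a4paper, total={16cm, 24cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Tight Bounds for Fractional Coloring of Degenerate Graphs with Any Forbidden Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\begin{center}\textbf{\textsf{Abstract}}\end{center}
We study how large the fractional chromatic number of a $d$-degenerate graph can be when a fixed graph $H$ is forbidden as a subgraph. For the triangle, the answer is $\Theta(d/\log d)$, as conjectured by Harris and proved by Martinsson. Brada\v{c}, Fox, Steiner, Sudakov and Zhang posed the problem for larger cliques, and asked whether even an upper bound of $o(d)$ holds.
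We determine the order of growth for every $H$. If $H$ contains a cycle, the answer is $\Theta(d/\log^{(m)} d)$, where $\log^{(m)}$ is the $m$-fold iterated logarithm. Here $m$ is the number of rounds needed to reduce $H$ to forests, when each round separates the current graphs into their blocks and deletes an independent set from each block.
In particular, Harris's bound holds precisely when every block of $H$ can be partitioned into an independent set and a forest. It already fails for the octahedron $K_{2,2,2}$, for which the answer is $\Theta(d/\log\log d)$. Our proof reduces $H$-free graphs to graphs whose iterated neighborhoods have a nested coloring, samples independent sets in those graphs by a sequential random process, and matches the resulting bound with a construction whose small subgraphs are tightly controlled.
\end{abstract}

\section{Introduction}

A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors. Coloring greedily along this order uses at most $d+1$ colors, and the clique $K_{d+1}$ shows that this many can be necessary. A basic question in graph coloring is how much can be saved when a fixed subgraph is forbidden.

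If $d$ bounds the maximum degree, the order of the saving is the same for every forbidden graph $H$ that contains a cycle. Johansson~\cite{Johansson} showed that $O(d/\log d)$ colors suffice for triangle-free graphs. Alon, Krivelevich and Sudakov~\cite{AKS} conjectured the same bound for every $H$, and a proof appears in a recent preprint~\cite{OpenAI}. If $d$ only bounds the degeneracy, there may be no saving at all, since there are $d$-degenerate graphs of arbitrarily large girth that need $d+1$ colors~\cite{KN}.

Harris~\cite{Harris} proposed that the saving returns for the \emph{fractional} chromatic number $\chi_f$. He conjectured that triangle-free $d$-degenerate graphs satisfy $\chi_f=O(d/\log d)$, and Martinsson~\cite{Martinsson} proved this (see also Martinsson and Steiner~\cite{MS}). This leads to the function
\[
 f_H(d)=\sup\{\chi_f(G): G \text{ is $d$-degenerate and has no subgraph isomorphic to } H\}.
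\]
Brada\v{c}, Fox, Steiner, Sudakov and Zhang~\cite[Problem~4.1]{BFSSZ} asked for the value of $f_{K_r}(d)$. They proved that $f_{K_r}(d)=\Omega(d/\log^{(r-2)}d)$, so the order of growth now depends on $H$. They also asked whether $f_{K_r}(d)=o(d)$ for $r\ge4$~\cite[Problem~6.4]{BFSSZ}. For a general graph $H$, this leaves open which rates are possible and which feature of $H$ decides the rate.

\subsection{Our Contributions}

We determine the order of $f_H(d)$ for every $H$. Let $\cD_0$ be the class of forests. For $m\ge1$, let $\cD_m$ be the class of graphs in which every block $B$ has an independent set $U$, possibly empty, with $B-U\in\cD_{m-1}$. The \emph{depth} $\dep(H)$ is the least $m$ with $H\in\cD_m$.

If $H$ is a forest, then $H$-free graphs have bounded degeneracy and $f_H$ is bounded. Our main theorem covers all other graphs.

\begin{theorem}\label{thm:main}
Let $H$ be a graph that contains a cycle, and let $m=\dep(H)$. There is a constant $C_H$ such that, as $d\to\infty$,
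\[
 (1-o(1))\,\frac{d}{\log^{(m)}d}\;\le\; f_H(d)\;\le\; C_H\,\frac{d}{\log^{(m)}d}.
\]
\end{theorem}

Table~\ref{tab:rates} lists some cases. The row for cliques answers the questions of~\cite{BFSSZ} up to the constant factor. The other rows show that neither the clique number nor the chromatic number of $H$ determines the rate: both equal $3$ for $K_{1,t,t}$ and for $K_{t,t,t}$. We also obtain the exact range of validity of Harris's bound.

\begin{corollary}\label{cor:harris}
We have $f_H(d)=O(d/\log d)$ if and only if every block of $H$ has an independent set whose deletion leaves a forest. For every other $H$, we have $f_H(d)\ge(1-o(1))\,d/\log\log d$.
\end{corollary}

\begin{table}[ht]
\centering
\begin{tabular}{lcc}
\toprule
$H$ & $\dep(H)$ & order of $f_H(d)$\\
\midrule
cycles, $K_{t,t}$, $K_{1,t,t}$ & $1$ & $d/\log d$\\
$K_4$, $K_{t,t,t}$ & $2$ & $d/\log\log d$\\
$K_r$ & $r-2$ & $d/\log^{(r-2)}d$\\
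complete $r$-partite, with a part of size one & $r-2$ & $d/\log^{(r-2)}d$\\
complete $r$-partite, with no part of size one & $r-1$ & $d/\log^{(r-1)}d$\\
\bottomrule
\end{tabular}
\caption{Instances of Theorem~\ref{thm:main}, for fixed $t\ge2$ and $r\ge3$.}
\label{tab:rates}
\end{table}

The upper bound has two parts. In Section~\ref{sec:reduce}, we show that an $H$-free degenerate graph can be covered evenly by subgraphs that carry a \emph{cell system}. This is a nested family of partitions of iterated neighborhoods, which ends in independent sets after $m$ steps. In Section~\ref{sec:process}, we sample a random independent set in any graph with a cell system, at the cost of one logarithm per step. In Section~\ref{sec:lower}, we prove the lower bound by constructing graphs in which all small subgraphs have depth below $m$. The proofs use only linear programming duality and the inequalities of Markov and Hoeffding.

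\subsection{Related Work}

\paragraph{Upper bounds for degenerate graphs.}
Martinsson~\cite{Martinsson} obtained the bound $(4+o(1))\,d/\log d$ for triangle-free graphs. He processes the vertices in order while updating weights, and analyzes each vertex through a modified process in which that vertex is never blocked. We use this change of measure in Lemma~\ref{lem:tilt}. Dhawan~\cite{Dhawan} extended the bound $O(d/\log d)$ to graphs whose neighborhoods have bounded chromatic number. In his process, an activated vertex either joins the independent set or favors a random color class among its later neighbors. For $m=1$, our process is essentially his. For larger $m$, we let vertices remember the classes that favored them and refine those classes further. Allen, Dhawan and Noel~\cite{ADN} proved sharp bounds, with leading constant $1$, for graphs of high girth. Locally sparse graphs are treated in~\cite{MS,DNR}.

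\paragraph{Lower-bound constructions.}
The lower bound for cliques is due to Brada\v{c} et al.~\cite[Theorem~1.6]{BFSSZ}, who use an iterated construction in the style of Zykov. Ours is an iteration of the same kind. To control all small subgraphs, we attach the new pieces along a sparse random hypergraph, as in high-girth versions of Descartes' construction~\cite{KN}. For $m=1$, we obtain graphs of large girth with $\chi_f\ge(1-o(1))\,d/\log d$, for which see also~\cite{ADN}.

\paragraph{Reductions between forbidden subgraphs.}
Removing rare configurations by passing to a random vertex subset is a standard step~\cite{AKS,Harris}. It is harder to apply under a degeneracy bound, because a vertex may have arbitrarily many later neighbors. We combine it with the double counting of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST}, and with an argument that splits a forbidden graph at a cut vertex. Arguments of the latter type are known in vertex Ramsey theory; see, for example,~\cite{DHKZ}. Lemma~\ref{lem:cut} is a version for graphs that are rare across many neighborhoods, without having to be absent from any of them.

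\section{Preliminaries}\label{sec:prelims}

All graphs are finite and simple, logarithms are natural, and $[q]=\{1,\dots,q\}$. Copies of a graph need not be induced. We write $E_t\vee F$ for the graph obtained from $F$ by adding $t$ pairwise nonadjacent vertices, each adjacent to all of $F$.

\paragraph{Fractional coloring.}
The number $\chi_f(G)$ is the least $y$ for which there is a random independent set $I$ with $\PP(v\in I)\ge1/y$ for every vertex $v$. By linear programming duality, every nonempty graph $G$ has a probability measure $\nu$ on $V(G)$ with $\nu(I)\le1/\chi_f(G)$ for every independent set $I$. We call it a \emph{dual measure}.

\paragraph{Blocks and depth.}
A \emph{block} is a maximal connected subgraph with no cut vertex of its own. Thus a block is an isolated vertex, a bridge, or a maximal $2$-connected subgraph. By induction, each class $\cD_m$ is closed under subgraphs and disjoint unions, and $\cD_{m-1}\subseteq\cD_m$. Moreover,
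\[
 \chi(H)-2\le\dep(H)\le\chi(H)-1 .
\]
The first inequality holds because the chromatic number of a graph is the maximum over its blocks. The second follows by deleting color classes. Since an independent set in a complete multipartite graph lies inside one part, the depths in Table~\ref{tab:rates} follow by induction on the number of parts.

Passing to blocks matters. Let $P$ be the path on four vertices. The only independent set of $E_2\vee P$ whose deletion leaves a forest is $E_2$. Take two copies of this graph and add an edge between their sets $E_2$. The result has depth $1$, although it cannot be partitioned into an independent set and a forest.

\paragraph{Ordered graphs and cell systems.}
Given a linear order on $V(G)$, let $N^-(v)$ and $N^+(v)$ be the sets of earlier and later neighbors of $v$. We call $G$ \emph{$d$-ordered} if $|N^-(v)|\le d$ for every $v$.

An \emph{$(m,q)$-cell system} in an ordered graph $G$ consists of vertex sets called \emph{cells}, each with a \emph{level} in $\{0,\dots,m\}$, generated as follows.
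\begin{itemize}
\item The only cell of level $0$ is $V(G)$.
\item For every cell $X$ of level $j<m$ and every $g\in X$, the set $X\cap N^+(g)$ is partitioned into $q$ possibly empty cells $X[g,1],\dots,X[g,q]$ of level $j+1$.
\end{itemize}
We require every cell of level $m$ to be an independent set. Cells generated by different sequences of choices count as different cells, even if they contain the same vertices.

For example, a $K_{m+2}$-free graph has an $(m,1)$-cell system, whose cells of level $j$ are the common later neighborhoods of the $j$-cliques. A graph with $q$-colorable neighborhoods has a $(1,q)$-cell system.

\section{From Forbidden Subgraphs to Cell Systems}\label{sec:reduce}

In this section, $G$ is a $d$-ordered graph. Lower bounds on ``large $d$'' depend only on the fixed graphs and exponents in each statement, and never on $G$ or on the number $D$ below.

A neighborhood in an $(E_t\vee F)$-free graph may well contain $F$. However, any one copy of $F$ lies in few neighborhoods, and this weaker property is the one we will iterate. Let $F$ be a nonempty graph. A finite family $(X_a)_{a\in A}$ of subsets of $V(G)$ is \emph{$(F,\delta,D)$-sparse} if
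\begin{itemize}
\item every vertex lies in $X_a$ for at most $D$ indices $a$, and
\item every copy of $F$ in $G$ has all its vertices in $X_a$ for at most $\delta D$ indices $a$.
\end{itemize}
Such a family is also $(F',\delta,D)$-sparse for every $F'$ that contains $F$. To \emph{split} a family into $q$ families means to partition each set as $X_a=X_a^1\cup\dots\cup X_a^q$, and to form the families $(X_a^c)_{a\in A}$ for $c\in[q]$. Empty parts are allowed, so $q$ can always be increased.

\paragraph{Reduction 1: Passing to blocks.}
We first show that a bounded split lets us cut the forbidden graph at a vertex.

\begin{lemma}\label{lem:cut}
Let $F=F_1\cup F_2$, where $F_1$ and $F_2$ have at least two vertices each and share exactly one vertex $x$. Let $k=|V(F)|$, let $\delta>0$, and put $\eta=\sqrt{k\delta}$. Every $(F,\delta,D)$-sparse family can be split into $2k^2+2$ families, each of which is $(F_1,\eta,D)$-sparse or $(F_2,\eta,D)$-sparse.
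\end{lemma}

\begin{proof}
The \emph{root} of a copy of $F_1$ or $F_2$ is the vertex that plays the role of $x$. Fix a vertex $v$. For each $a$ with $v\in X_a$, we build a list $L(a,v)$ of copies of $F_1$ rooted at $v$, starting from the empty list. Such a copy $Q$ is \emph{addable at $a$} if $V(Q)\subseteq X_a$, the list $L(a,v)$ has fewer than $k$ members, and $Q$ meets each of them only in $v$.

As long as some $Q$ is addable at more than $\eta D$ indices, add it to all of the corresponding lists. The lists of $v$ have total capacity at most $kD$. Hence the procedure stops, and at most $k/\eta$ distinct copies appear in these lists. Do this for every $v$.

Let $Y_a$ be the set of $v\in X_a$ with $|L(a,v)|=k$. We claim that $(Y_a)$ is $(F_2,\eta,D)$-sparse. Let $R$ be a copy of $F_2$ rooted at $v$, and suppose that $V(R)\subseteq Y_a$. The $k$ members of $L(a,v)$ are disjoint outside $v$, and $R$ has fewer than $k$ other vertices. So some member $Q$ meets $R$ only in $v$, and $Q\cup R$ is a copy of $F$ inside $X_a$. For fixed $R$, there are at most $k/\eta$ possibilities for $Q$, and each accounts for at most $\delta D$ indices. The total is at most $k\delta D/\eta=\eta D$.

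On $X_a\setminus Y_a$, draw an arc from $v$ to every other vertex that occurs in a member of $L(a,v)$. All outdegrees are at most $k^2$. The underlying graph is therefore $2k^2$-degenerate, and it has a proper coloring with classes $X_a^1,\dots,X_a^{2k^2+1}$. If a copy $Q$ of $F_1$ rooted at $v$ lies in $X_a^c$, then $L(a,v)$ is not full and $Q$ meets its members only in $v$. Thus $Q$ is still addable at $a$. By the stopping rule, this happens for at most $\eta D$ indices. So $(X_a^c)_{a\in A}$ is $(F_1,\eta,D)$-sparse for each $c$.
\end{proof}

\begin{lemma}\label{lem:blocks}
Let $F$ be a nonempty graph, and let $J$ be a graph with at least one edge that contains a copy of every block of $F$. For every $\eps\in(0,1]$, there are $\eps'\in(0,1]$ and $q$ such that, for large $d$, every $(F,d^{-\eps},D)$-sparse family can be split into $q$ families that are $(J,d^{-\eps'},D)$-sparse.
\end{lemma}

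\begin{proof}
Add to $F$ a new vertex with one neighbor in each component. This preserves sparseness, and all new blocks are edges. We may therefore assume that $F$ is connected and has at least two vertices, and we induct on its number of blocks.

If there is one block, then $J$ contains $F$ and no split is needed. Otherwise, cut $F$ at a cut vertex into connected graphs $F_1$ and $F_2$, each made up of fewer blocks of $F$. Apply Lemma~\ref{lem:cut}, where $\eta\le d^{-\eps/3}$ for large $d$. Then apply the induction hypothesis to each resulting family.
\end{proof}

\paragraph{Reduction 2: Passing to neighborhoods.}
Next, we remove an independent set from the forbidden graph by intersecting with the later neighborhood of a single vertex.

\begin{lemma}\label{lem:links}
Let $F$ be a nonempty graph, $t\ge1$ and $\eps\in(0,1]$. For large $d$, if $(X_a)_{a\in A}$ is $(E_t\vee F,d^{-\eps},D)$-sparse, then the family
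\[
 \bigl(X_a\cap N^+(g)\bigr)_{a\in A,\;g\in X_a}
\]
is $(F,d^{-\eps/(t+2)},Dd)$-sparse.
\end{lemma}

\begin{proof}
If $v\in X_a\cap N^+(g)$, then $v\in X_a$ and $g\in N^-(v)$. This allows at most $Dd$ pairs $(a,g)$.

Fix a copy $Q$ of $F$, and let $P=\bigcap_{v\in V(Q)}N^-(v)$, so that $|P|\le d$. For each of the at most $D$ indices $a$ with $V(Q)\subseteq X_a$, let $n_a=|P\cap X_a|$. The number of new sets containing $Q$ is $\sum_a n_a$. Every $t$-subset of $P$ forms a copy of $E_t\vee F$ with $Q$, and hence
\[
 \sum_a\binom{n_a}{t}\le\frac{d^t}{t!}\,d^{-\eps}D .
\]
Put $\beta=d^{-\eps/(t+1)}$, and note that $\beta d\ge\sqrt d\ge2t$ for large $d$. An index with $n_a>\beta d$ contributes at least $(\beta d/2)^t/t!$ to the left side. So there are at most $2^t\beta^{-t}d^{-\eps}D=2^t\beta D$ such indices. It follows that
\[
 \sum_a n_a\le D\cdot\beta d+2^t\beta D\cdot d\le d^{-\eps/(t+2)}\,Dd
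\]
for large $d$.
\end{proof}

\paragraph{Full reduction.}
Alternating the two reductions gives nested partitions in which each edge survives to the last level only rarely. Random sampling then removes the surviving edges.

\begin{theorem}\label{thm:reduction}
Let $\dep(H)=m\ge1$. There are $q\ge1$ and $\gamma\in(0,1)$ such that the following holds for large $d$. Every $H$-free $d$-ordered graph $G$ has a random vertex subset $W$ such that
\begin{enumerate}
\item $\PP(v\in W)\ge d^{\gamma-1}/(2q)$ for every vertex $v$, and
\item $G[W]$ is always $\lfloor4d^\gamma\rfloor$-ordered and has an $(m,q)$-cell system.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $F_m=H$. Given $F_j\in\cD_j$ with $j\ge1$, choose in each block $B$ of $F_j$ an independent set $U_B$ with $B-U_B\in\cD_{j-1}$. Let $F_{j-1}$ be the disjoint union of all the graphs $B-U_B$ and one isolated vertex. Then $F_{j-1}\in\cD_{j-1}$. For a sufficiently large constant $t$, every block of $F_j$ is contained in $J_j=E_t\vee F_{j-1}$. Every block of the forest $F_0$ is contained in $J_0=K_2$.

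We construct families in stages $0,\dots,m$, such that those of stage $j$ are $(J_{m-j},d^{-\eps_j},d^j)$-sparse for some constant $\eps_j\in(0,1]$. The family consisting of the single set $V(G)$ is $(H,d^{-1},1)$-sparse. Splitting it by Lemma~\ref{lem:blocks} gives stage $0$. Given a family of stage $j<m$, Lemma~\ref{lem:links} produces a family that is sparse for $F_{m-j-1}$. Splitting that family by Lemma~\ref{lem:blocks} gives families of stage $j+1$. We may assume that all splits have the same number $q$ of parts, where $q$ depends only on $H$.

A set $X$ of stage $j$ has an address $(c_0,g_1,c_1,\dots,g_j,c_j)$. Here $c_i\in[q]$ records the part taken in a split, and $g_i$ records the vertex used in Lemma~\ref{lem:links}. We call $g_1,\dots,g_j$ the \emph{hubs} of $X$. They are distinct, and each is an earlier neighbor of every vertex of $X$.

Write $\eps=\eps_m$. An \emph{obstruction for $u$} is a tuple $(g_1,\dots,g_m,p)$ such that $p\in N^-(u)$ and some set of stage $m$ with hubs $g_1,\dots,g_m$ contains both $p$ and $u$. Its entries are $m+1$ distinct earlier neighbors of $u$. There are $q^{m+1}$ families of stage $m$, and each is $(K_2,d^{-\eps},d^m)$-sparse. Summing over the at most $d$ choices of $p$ shows that $u$ has at most $q^{m+1}d^{m+1-\eps}$ obstructions.

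Let $\gamma=\eps/(m+2)$, and select each vertex independently with probability $d^{\gamma-1}$. Call $u$ \emph{good} if it has at most $4d^\gamma$ selected earlier neighbors and none of its obstructions is entirely selected. By Markov's inequality, the first condition fails with probability at most $1/4$. The second fails with probability at most
\[
 q^{m+1}d^{m+1-\eps}\,d^{(\gamma-1)(m+1)}=q^{m+1}d^{-\gamma}\le\tfrac14 .
\]
Neither condition depends on whether $u$ itself is selected.

Independently, choose $c_0\in[q]$ uniformly. Let $W$ consist of the selected good vertices in the stage-$0$ set with address $(c_0)$. The stage-$0$ sets partition $V(G)$, so the first assertion holds. By goodness, $G[W]$ is $\lfloor4d^\gamma\rfloor$-ordered.

Finally, take all sets whose address starts with $c_0$ and whose hubs lie in $W$, and intersect them with $W$. These intersections are nested as required for a cell system in $G[W]$. An edge inside a cell of level $m$ would give its later endpoint an entirely selected obstruction. Hence the cells of level $m$ are independent.
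\end{proof}

\section{Sampling Independent Sets from a Cell System}\label{sec:process}

Throughout this section, $G$ is a $d$-ordered graph with an $(m,q)$-cell system, where $m,q\ge1$ are fixed.

\subsection{The Process}

Let $\tau\ge1$ be a parameter. Starting from $M_0=B_0=1$, define for $j=0,\dots,m-1$
\begin{equation}\label{eq:parameters}
 K_j=(m+1)qM_j,\qquad M_{j+1}=\lceil2m\tau B_j\rceil,\qquad B_{j+1}=B_jK_j^{M_{j+1}} .
\end{equation}
We assume that $\tau B_m\le d$, and we choose $\tau$ accordingly in Section~\ref{sec:finish}.

Each vertex $v$ has a weight $w(v)$ and \emph{holds} some cells, all of which contain $v$. Initially, $w(v)=\tau/d$ and $v$ holds only the cell of level $0$. A vertex is \emph{alive} while its weight is positive. When it \emph{dies}, its weight becomes $0$ permanently.

For adjacent alive vertices $g$ and $u$, let $\ell(g,u)$ be the largest level of a cell held by both. Cells of level $m$ are independent, so $0\le\ell(g,u)\le m-1$.

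Start with $I=\emptyset$ and process the vertices in order. The step of a dead vertex does nothing. The step of an alive vertex $g$ is as follows.
\begin{enumerate}
\item Each alive $u\in N^+(g)$ picks a cell $X$ of level $\ell(g,u)$ held by both $g$ and $u$, breaking ties by a fixed rule. The \emph{request} of $u$ is the cell $X[g,c]$ that contains $u$.
\item The vertex $g$ \emph{fires} with probability $w(g)$. If it does not fire, the step ends with no change.
\item If $g$ fires, it draws one outcome. The outcome \textsc{join} has probability $1/(m+1)$ and adds $g$ to $I$. For every cell $X$ of level $j<m$ held by $g$ and every $c\in[q]$, the outcome $X[g,c]$ has probability $1/K_j$. The remaining probability goes to a blank outcome.
\item Every alive $u\in N^+(g)$ whose request is not the outcome dies. Suppose that the request of $u$ is the outcome, and that it has level $j+1$. If $u$ already holds $M_{j+1}$ cells of that level, then $u$ \emph{overflows} and dies. Otherwise, $u$ acquires the cell and its weight is multiplied by $K_j$.
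\end{enumerate}

Let $n_j(v)$ be the number of cells of level $j$ held by $v$. We always have $n_j(v)\le M_j$. Hence the outcomes of level $j+1$ have total probability at most $qM_j/K_j=1/(m+1)$, and the distribution of the outcome is well defined. Also, an alive vertex has weight
\begin{equation}\label{eq:weight}
 w(v)=\frac{\tau}{d}\prod_{i=0}^{m-1}K_i^{\,n_{i+1}(v)}\le\frac{\tau B_m}{d}\le1,
\end{equation}
so the firing probabilities are valid. When a vertex joins $I$, all its later neighbors die. Thus $I$ is independent.

\subsection{The Process as Seen from One Vertex}

Fix a vertex $u$. Let $\PP_u$ be the law of the process with one modification: whenever an earlier neighbor of $u$ fires while $u$ is alive, the outcome is the request of $u$. Write $\EE_u$ for the corresponding expectation. Under $\PP_u$, the vertex $u$ can die only by overflowing.

\begin{lemma}\label{lem:tilt}
We have
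\[
 \PP(u\in I)=\frac{\tau}{(m+1)d}\;\PP_u(u\text{ is alive at the start of its step}).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be a history of the steps before $u$ that leaves $u$ alive. Every firing of an earlier neighbor of $u$ in $\omega$ produced the request of $u$. If that request had level $j+1$, it had conditional probability $1/K_j$ under $\PP$ and $1$ under $\PP_u$, and it multiplied $w(u)$ by $K_j$. All other transition probabilities agree. The weight $w_\omega(u)$ at the end of $\omega$ therefore satisfies
\[
 \PP(\omega)\,w_\omega(u)=\frac{\tau}{d}\,\PP_u(\omega).
\]
Given $\omega$, the vertex $u$ joins $I$ with probability $w_\omega(u)/(m+1)$. Summing over $\omega$ proves the lemma.
\end{proof}

The modification also increases the weights of neighbors of $u$ that make the same requests as $u$. However, each such increase gives the neighbor a cell in common with $u$. The next lemma uses this to bound the weight at level $j$ in terms of the lower levels alone.

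\begin{lemma}\label{lem:level}
Let $p\in N^-(u)$ and $0\le j<m$. At the start of the step of $p$,
\[
 \EE_u\bigl[\,w(p)\cdot\mathbf 1\{p\text{ and }u\text{ are alive and }\ell(p,u)\le j\}\,\bigr]\le\frac{\tau B_j}{d}.
\]
\end{lemma}

\begin{proof}
At any time up to the start of the step of $p$, define
\[
 Z=\frac{w(p)}{\prod_{i<j}K_i^{\,n_{i+1}(u)}}
\]
if $p$ and $u$ are alive and $\ell(p,u)\le j$, and define $Z=0$ otherwise. Initially $Z=\tau/d$, and the denominator never exceeds $B_j$. It suffices to show that $Z$ is a supermartingale under $\PP_u$.

Deaths are permanent and $\ell(p,u)$ never decreases, so $Z$ stays at $0$ once it gets there. Suppose that $Z>0$ and that a vertex $g$ before $p$ fires. A cell $X[g,c]$ can be acquired only in this step, and only by neighbors of $g$. Thus $\ell(p,u)$ can change only if $g$ is adjacent to both $p$ and $u$. We distinguish three cases.

If $g$ is not adjacent to $p$, then $w(p)$ is unchanged and the denominator does not decrease. So $Z$ does not increase.

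If $g$ is adjacent to $p$ but not to $u$, then the state of $u$ is unchanged and the outcome has its original distribution. Let the request of $p$ have level $i+1$. With probability $1/K_i$, the weight $w(p)$ is multiplied by at most $K_i$, and otherwise it becomes $0$. So $Z$ does not increase in expectation.

If $g$ is adjacent to both, then the outcome is the request of $u$, say of level $i+1$. If either vertex dies, then $Z$ becomes $0$. Otherwise, both acquire this cell. For $i\ge j$, this makes $\ell(p,u)>j$, and again $Z$ becomes $0$. For $i<j$, the numerator and the denominator are both multiplied by $K_i$, and $Z$ is unchanged.
\end{proof}

\begin{lemma}\label{lem:marginal}
Every vertex $u$ satisfies $\PP(u\in I)\ge\tau/(2(m+1)d)$.
\end{lemma}

\begin{proof}
Let $R_j$ be the number of vertices $p\in N^-(u)$ that fire at a time when $u$ is alive and $\ell(p,u)=j$. Summing Lemma~\ref{lem:level} over the at most $d$ choices of $p$ gives $\EE_u R_j\le\tau B_j$.

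An overflow of $u$ at level $j+1$ requires $R_j>M_{j+1}\ge2m\tau B_j$. By Markov's inequality, this has probability at most $1/(2m)$ under $\PP_u$. There are $m$ levels at which $u$ can overflow, so $u$ stays alive with probability at least $1/2$. Now apply Lemma~\ref{lem:tilt}.
\end{proof}

\subsection{The Upper Bound}\label{sec:finish}

It remains to see how large $\tau$ can be.

\begin{theorem}\label{thm:cells}
For all $m,q\ge1$, there is a constant $C$ such that, for large $d$, every $d$-ordered graph $G$ with an $(m,q)$-cell system satisfies $\chi_f(G)\le Cd/\log^{(m)}d$.
\end{theorem}

\begin{proof}
Let $b_j=\log B_j$ and $a=3m\log((m+1)q)$. By~\eqref{eq:parameters}, we have $b_1\le a\tau$, and $B_j\ge4^\tau\ge\max\{4,\tau\}$ for $j\ge1$. For $1\le j<m$, it follows that $M_j$ and $M_{j+1}$ are at most $3mB_j^2$. If $\tau$ is large in terms of $m$ and $q$, then
\[
 b_{j+1}=b_j+M_{j+1}\log K_j\le B_j^3,
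 \qquad\text{and hence}\qquad 4b_{j+1}\le B_j^4=e^{4b_j}.
\]
Iterating this inequality gives $\tau B_m\le e^{4b_m}\le\exp^{(m)}(4a\tau)$, where $\exp^{(m)}$ is the $m$-fold iterated exponential. For large $d$, the choice $\tau=\log^{(m)}d/(4a)$ therefore satisfies $\tau B_m\le d$. Lemma~\ref{lem:marginal} gives the theorem with $C=8(m+1)a$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $G$ be $H$-free and $d$-degenerate, and fix an order that makes it $d$-ordered. Draw $W$ as in Theorem~\ref{thm:reduction}, and put $d'=\lfloor4d^\gamma\rfloor$. Given $W$, draw an independent set of $G[W]$ using Theorem~\ref{thm:cells}. Each vertex of $G$ belongs to this set with probability at least
\[
 \frac{d^{\gamma-1}}{2q}\cdot\frac{\log^{(m)}d'}{Cd'}\ge\frac{\log^{(m)}(d^\gamma)}{8qCd}.
\]
Since $\log^{(m)}(d^\gamma)\ge\gamma\log^{(m)}d$ for large $d$, we may take $C_H=8qC/\gamma$.
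\end{proof}

\section{The Matching Lower Bound}\label{sec:lower}

We now construct graphs with large fractional chromatic number whose small subgraphs have small depth. The basic operation takes many disjoint copies of a graph $G$, and joins copies of a second graph $\Gamma$ to sparsely chosen sets of $s$ vertices. An independent set can enter a copy of $\Gamma$ only if it misses the corresponding $s$ vertices.

\begin{lemma}\label{lem:step}
Let $G$ and $\Gamma$ be nonempty graphs that are $d_G$-degenerate and $d_\Gamma$-degenerate, and put $x=\chi_f(G)$. For all integers $s\ge2$ and $h\ge3$, there is a graph $G'$ such that
\begin{enumerate}
\item $G'$ is $\max\{d_G,s+d_\Gamma\}$-degenerate,
\item every $2$-connected subgraph of $G'$ on at most $h$ vertices is isomorphic to a subgraph of $G$ or of $E_s\vee\Gamma$, and
\item $\chi_f(G')\ge x(1-e^{-s/x})+\chi_f(\Gamma)-\frac14$.
\end{enumerate}
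\end{lemma}

\begin{proof}
We choose a small $\delta>0$, then a large integer $\kappa$, and then a large integer $n$. Let $G_0$ be the disjoint union of $n$ copies of $G$. Let $\nu$ be the average of their dual measures, so that $\nu(I)\le1/x$ for every independent set $I$ of $G_0$.

Sample $\kappa n$ tuples of length $s$, with all entries drawn independently from $\nu$. Fix $I\subseteq V(G_0)$. By Hoeffding's inequality, the fraction of tuples that miss $I$ exceeds $(1-\nu(I))^s+\delta$ with probability at most $e^{-2\delta^2\kappa n}$. There are $2^{n|V(G)|}$ sets $I$. For large $\kappa$, with probability more than $1/2$, this happens for none of them.

Consider the bipartite incidence multigraph whose nodes are the tuples and the copies of $G$, with one edge for each entry of each tuple. Each entry lies in a uniformly random copy. For $l\ge1$, the expected number of cycles of length $2l$, where parallel edges count as cycles of length $2$, is at most
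\[
 (\kappa n)^l\,n^l\,s^{2l}\,n^{-2l}=(\kappa s^2)^l .
\]
With probability at least $1/2$, the number of cycles of length at most $h$ is therefore bounded independently of $n$.

Fix a sample with both properties, and delete one tuple from each of these cycles. The incidence graph now has no cycle of length at most $h$. In particular, each remaining tuple is a set $S$ of $s$ vertices from distinct copies. For large $n$ and every $I\subseteq V(G_0)$, the fraction of remaining tuples that miss $I$ is at most
\begin{equation}\label{eq:miss}
 (1-\nu(I))^s+2\delta .
\end{equation}
Obtain $G'$ from $G_0$ by adding, for every remaining tuple $S$, a new copy $\Gamma_S$ of $\Gamma$ and all edges between $S$ and $\Gamma_S$.

(1) Order the copies of $G$ first and the graphs $\Gamma_S$ afterwards, each in a degeneracy order.

(2) Map every vertex of $G_0$ to the node of its copy, and every vertex of $\Gamma_S$ to the node $S$. Each edge of $G'$ maps to a node or to an edge of the incidence graph. Let $B$ be a $2$-connected subgraph on at most $h$ vertices. Its image is connected and has at most $h$ nodes, so it is a tree. If this tree is a single node, then $B$ lies in a copy of $G$ or of $\Gamma$.

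Otherwise, consider a tree edge between a tuple $S$ and a copy of $G$, and let $v$ be the unique vertex of $S$ in that copy. All edges of $B$ that map to this tree edge contain $v$. Since $v$ is not a cut vertex of $B$, it is the only vertex of $B$ that maps to the copy's side of the tree edge. Hence every copy node of the tree is a leaf, and the tree is a star centered at one tuple $S$. Moreover, $V(B)\subseteq S\cup V(\Gamma_S)$, and this set induces $E_s\vee\Gamma$.

(3) Let $y=\chi_f(G')$, and let $I'$ be a random independent set of $G'$ that contains each vertex with probability at least $1/y$. Put $I=I'\cap V(G_0)$. Let $\nu_S$ be a dual measure of $\Gamma_S$. The set $I'$ meets $\Gamma_S$ only when $I$ misses $S$, so
\[
 \frac1y\le\EE\,\nu_S\bigl(I'\cap V(\Gamma_S)\bigr)\le\frac{\PP(I\cap S=\emptyset)}{\chi_f(\Gamma)} .
\]
For $z\in[0,1/x]$, convexity gives $(1-z)^s\le e^{-sz}\le1-xz(1-e^{-s/x})$. Averaging over $S$, and using~\eqref{eq:miss} and $\EE\,\nu(I)\ge1/y$, we get
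\[
 \frac{\chi_f(\Gamma)}{y}\le\EE\bigl[(1-\nu(I))^s\bigr]+2\delta\le1+2\delta-\frac{x(1-e^{-s/x})}{y}.
\]
Thus $(1+2\delta)y\ge x(1-e^{-s/x})+\chi_f(\Gamma)$, which gives the claim for small $\delta$.
\end{proof}

Repeating the operation with the same $\Gamma$ does not increase the degeneracy further, and it creates no new kinds of small $2$-connected subgraphs. We can therefore repeat it for as long as the fractional chromatic number grows.

\begin{lemma}\label{lem:iterate}
Let $\Gamma$ be a nonempty $d_\Gamma$-degenerate graph, and let $s\ge e^2\chi_f(\Gamma)$ and $h\ge3$ be integers. There is an $(s+d_\Gamma)$-degenerate graph $G$ with
\[
 \chi_f(G)\ge\frac{s}{\log(s/\chi_f(\Gamma))},
\]
in which every $2$-connected subgraph on at most $h$ vertices is isomorphic to a subgraph of $E_s\vee\Gamma$.
\end{lemma}

\begin{proof}
Start with a single vertex and apply Lemma~\ref{lem:step} repeatedly. Both structural properties hold throughout. As long as the current fractional chromatic number $x$ is below the stated bound, we have $x\le s/2$ and $e^{-s/x}\le\chi_f(\Gamma)/s$. Hence $xe^{-s/x}\le\chi_f(\Gamma)/2$, and the next application increases $x$ by at least $\chi_f(\Gamma)/2-1/4\ge1/4$. The bound is reached after finitely many steps.
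\end{proof}

\begin{theorem}\label{thm:lower}
Fix $m\ge1$ and $h\ge3$. As $d\to\infty$, there are $d$-degenerate graphs $G$ with $\chi_f(G)\ge(1-o(1))\,d/\log^{(m)}d$ in which every subgraph on at most $h$ vertices belongs to $\cD_{m-1}$.
\end{theorem}

\begin{proof}
We induct on $m$. For $m=1$, apply Lemma~\ref{lem:iterate} with $\Gamma=K_1$ and $s=d$. Since $E_s\vee K_1$ is a star, the resulting graph has no cycle of length at most $h$.

For $m\ge2$, put $d'=\lfloor d/\log^{(m)}d\rfloor$ and $s=d-d'$. Let $\Gamma$ be the $d'$-degenerate graph given by the induction hypothesis for $m-1$. Then
\[
 (1-o(1))\,\frac{d}{\log^{(m)}d\cdot\log^{(m-1)}d}\le\chi_f(\Gamma)\le d'+1 .
\]
It follows that $s/\chi_f(\Gamma)\to\infty$ and $\log(s/\chi_f(\Gamma))\le(1+o(1))\log^{(m)}d$. Since $s=(1-o(1))d$, Lemma~\ref{lem:iterate} gives a $d$-degenerate graph $G$ with the required fractional chromatic number.

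Let $B$ be a block of a subgraph of $G$ on at most $h$ vertices. Either $B$ is a vertex or an edge, or it embeds in $E_s\vee\Gamma$. In the latter case, the vertices mapped to $E_s$ form an independent set of $B$. Deleting them leaves a subgraph of $\Gamma$ on at most $h$ vertices, which belongs to $\cD_{m-2}$. Hence the subgraph belongs to $\cD_{m-1}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:lower} with $m=\dep(H)$ and $h=|V(H)|$. Since $H\notin\cD_{m-1}$, the resulting graphs are $H$-free.
\end{proof}

Corollary~\ref{cor:harris} follows, because its condition says exactly that $\dep(H)\le1$.

\section{Conclusion}

We determined, for every fixed graph $H$, the order of the largest fractional chromatic number of an $H$-free $d$-degenerate graph. Apart from the bounded case of forests, the only rates are $d/\log^{(m)}d$ for $m\ge1$, and the depth of $H$ selects the rate. The same holds when finitely many graphs are forbidden, with $m$ the smallest of their depths, because Theorem~\ref{thm:lower} avoids all of them at once.

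We have not determined the leading constants. Our lower bound has constant $1$ for every $H$, while the constant in our upper bound depends on $H$ and has not been optimized. It would be interesting to know whether an absolute constant suffices once $d$ is large in terms of $H$. Another direction is to find the parameter that replaces depth for degenerate hypergraphs.

\begin{thebibliography}{99}

\bibitem{ADN} P.~Allen, A.~Dhawan and J.~A.~Noel. Sharp bounds for the fractional chromatic number of high-girth $d$-degenerate graphs. arXiv:2607.26271, 2026.

\bibitem{AKS} N.~Alon, M.~Krivelevich and B.~Sudakov. Coloring graphs with sparse neighborhoods. \emph{Journal of Combinatorial Theory, Series B}, 77:73--82, 1999.

\bibitem{BFSSZ} D.~Brada\v{c}, J.~Fox, R.~Steiner, B.~Sudakov and S.~Zhang. Coloring small locally sparse degenerate graphs and related problems. arXiv:2601.15245, 2026.

\bibitem{Dhawan} A.~Dhawan. Fractional coloring via entropy. arXiv:2603.17730, 2026.

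\bibitem{DNR} A.~Dhawan, H.~Nguyen and R.~A.~Rathi. Fractional DP-colorings of $d$-degenerate locally sparse graphs. arXiv:2609.10978, 2026.

\bibitem{DHKZ} S.~Diskin, I.~Hoshen, M.~Krivelevich and M.~Zhukovskii. On vertex Ramsey graphs with forbidden subgraphs. \emph{Discrete Mathematics}, 347, 2024.

\bibitem{Harris} D.~G.~Harris. Some results on chromatic number as a function of triangle count. \emph{SIAM Journal on Discrete Mathematics}, 33:546--563, 2019.

\bibitem{Johansson} A.~Johansson. Asymptotic choice number for triangle free graphs. DIMACS technical report, 1996.

\bibitem{KN} A.~V.~Kostochka and J.~Ne\v{s}et\v{r}il. Properties of Descartes' construction of triangle-free graphs with high chromatic number. \emph{Combinatorics, Probability and Computing}, 8:467--472, 1999.

\bibitem{KST} T.~K\H{o}v\'ari, V.~T.~S\'os and P.~Tur\'an. On a problem of K.~Zarankiewicz. \emph{Colloquium Mathematicum}, 3:50--57, 1954.

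\bibitem{Martinsson} A.~Martinsson. Triangle-free $d$-degenerate graphs have small fractional chromatic number. arXiv:2501.18238, 2025.

\bibitem{MS} A.~Martinsson and R.~Steiner. Random independent sets in triangle-free graphs. \emph{Forum of Mathematics, Sigma}, 2025.

\bibitem{OpenAI} OpenAI. Correspondence coloring graphs with a forbidden clique. Preprint, \url{github.com/openai/math}, 2026.

\end{thebibliography}

\end{document}
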